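\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem*{construction}{VOA Construction}
\newtheorem*{remark}{Remark}

\newcommand{\h}{\mathbf{h}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\mc}{\mathcal}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\oa}{\mathrm{OA}}
\newcommand{\voa}{\mathrm{VOA}}
\newcommand{\GF}{\mathrm{GF}}

\begin{document}

\title{Matroidal Entropy Functions: Duality, Nonlinear
Representations and Excluded Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The p-characteristic set $\chi_M$ of a matroid $M$ consists of the integers
$v\ge2$ for which $\log v\cdot\br_M$ is an entropy function. Chen, Cheng and
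Bai conjectured that $\chi_{M^*}=\chi_M$. We construct a connected matroid $M$
with $2^{28}\in\chi_M$ whose dual is not even almost entropic, so that
$\chi_{M^*}=\emptyset$. It follows that an entropic matroid need not be
multilinear, and that the dual of an ideal access structure can have
information ratio greater than one. We also prove the converse of their
condition for $\chi_M=\chi_{U_{2,4}}$, and show that the condition must be
amended to exclude long whirls. This determines the class and its excluded
minors up to one integer between $2$ and $73$.

Index terms---almost entropic polymatroid, duality, entropy function,
excluded minor, matroid, secret sharing, variable strength orthogonal array
\end{abstract}

\section{Introduction}
\label{sec:intro}

A discrete random vector $(X_e:e\in N)$ has the entropy function
$A\mapsto H(X_A)$, $A\subseteq N$. Let $\Gamma^*_N$ be the set of all such
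functions. For a matroid $M$ on $N$ with rank function $\br_M$, put
\[
  \chi_M=\{v\in\mathbb Z: v\ge2,\ \log v\cdot\br_M\in\Gamma^*_N\}.
\]
This is the \emph{p-characteristic set} of $M$. We call $M$ \emph{entropic} if
$\chi_M\ne\emptyset$. The same notion appears as representation by partitions
\cite{M99}, as almost affine codes \cite{SA98}, as ideal secret sharing
\cite{BD91}, and as variable strength orthogonal arrays (VOAs) \cite{CCB21}.

Chen, Cheng and Bai \cite{CCB} proved that $\chi_M$ contains every $v\ge2$
exactly when $M$ is regular. They stated a sufficient condition for $\chi_M$ to
equal $\chi_{U_{2,4}}=\{v\ge3:v\ne6\}$, and asked for the corresponding
excluded minors. They also conjectured \cite[Conjecture 1]{CCB} that
\begin{equation}
  \label{conj}
  \chi_{M^*}=\chi_M\quad\text{for every matroid }M.
\end{equation}

At small levels \eqref{conj} holds because only linearly representable matroids
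occur. For $v=2,3,4,5$ we have $v\in\chi_M$ if and only if $M$ is
$\GF(v)$-representable \cite{BC94,KK4,BBFM,KK5}, and $6\in\chi_M$ if and only
if $M$ is regular \cite{BBFM}. In the other direction, Kaced \cite{K18} showed
that almost entropic polymatroids are not closed under duality, and Csirmaz
\cite{C21} obtained from this an almost entropic matroid whose dual is not
almost entropic. That construction passes through limits and provides no VOA.
For entropic matroids, equivalently for perfect ideal secret sharing, the
duality problem was left open \cite[Conjectures 1 and 2]{C21}. So was the
question of Simonis and Ashikhmin \cite{SA98} whether every entropic matroid is
multilinear; it is still listed as open in \cite{KK5}.

In this paper we disprove \eqref{conj} in a strong form. Theorem \ref{main}
gives an entropic matroid whose dual is not almost entropic, and this answers
all the questions in the preceding paragraph. We start from an orthogonal array
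whose columns satisfy four-term relations in several different abelian groups
on the same set of symbols, and we record each relation by attaching a wheel.
In the dual matroid, information inequalities force the relations to hold in a
single binary space, where they are inconsistent. The use of $\mathbb Z_4$
alongside $\mathbb Z_2^2$, in different coordinates, is inspired by the
nonlinear network code of Dougherty, Freiling and Zeger \cite{DFZ05}. A
related failure of duality for network codes is in \cite{DZ06}.

We then turn to the matroids with $\chi_M=\chi_{U_{2,4}}$. We prove that their
$3$-connected components are regular matroids or whirls, which is the converse
of \cite[Theorem 7]{CCB}. We also show that long whirls have no VOA of level
$10$, so that theorem needs a bound on the rank of the whirls. Theorem
\ref{class} is the resulting characterization. It involves one integer
$r_0\le73$ that we do not determine.

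Section \ref{sec:pre} collects the results we quote. Section \ref{sec:con}
contains the constructions, and Section \ref{sec:pst} proves the two theorems.
Section \ref{sec:disc} gives the consequences for representations and secret
sharing, and some questions. No proof given here uses a computer.

\section{Preliminaries}
\label{sec:pre}

\subsection{Matroids and variable strength orthogonal arrays}

Matroid terminology follows \cite{O11}. We write $\cl_M$ for closure. For
$e\notin A$,
\begin{equation}
  \label{dualcl}
  e\in\cl_{M^*}(A)\iff e\notin\cl_M(N-A-e).
\end{equation}

\begin{definition}[\cite{CCB21}]
Let $M=(N,\br)$ be a loopless matroid. A $\voa(M,v)$ is an array with
$v^{\br(N)}$ rows and columns indexed by $N$, over $v$ symbols, such that for
every $A\subseteq N$ each sub-row on $A$ that occurs does so exactly
$v^{\br(N)-\br(A)}$ times. A $\voa(U_{2,n},v)$ is called an $\oa(2,n,v)$.
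\end{definition}

For connected $M$ of rank at least $2$, we have $v\in\chi_M$ if and only if a
$\voa(M,v)$ exists \cite{M99,CCB21}. Keeping the rows with prescribed entries
on a set $C$ gives a $\voa(M/C,v)$. We use the following facts from
\cite[Theorems 2 and 4, Corollary 1, Proposition 7]{CCB}.

\begin{lemma}
\label{known}
If $M'$ is a minor of $M$, then $\chi_M\subseteq\chi_{M'}$. If $M$ is regular,
then $\chi_M=\{v:v\ge2\}$. In general, $\chi_M$ is the intersection of the
p-characteristic sets of the $3$-connected components of $M$, that is, of the
pieces in its decomposition by direct sums and $2$-sums.
\end{lemma}

\subsection{Almost entropic polymatroids}

A polymatroid $\h$ on $E$ is \emph{almost entropic} if it lies in the closure
of $\Gamma^*_E$. This closure is a convex cone, so the rank function of an
entropic matroid is almost entropic. We write unions by juxtaposition and put
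\[
 \h(A|C)=\h(AC)-\h(C),\qquad I(A;B|C)=\h(A|C)-\h(A|BC),\qquad
 \cl(A)=\{e:\h(e|A)=0\}.
\]
A \emph{point} is an element $e$ with $\h(e)=1$. A set $Z$ is a \emph{circuit}
of $\h$ if $\h(Y)=\min\{|Y|,|Z|-1\}$ for all $Y\subseteq Z$. Submodularity
gives
\begin{equation}
  \label{meet}
  T\subseteq\cl(PC)\cap\cl(QC)\ \Longrightarrow\ \h(T|C)\le I(P;Q|C).
\end{equation}
We need two standard extension properties.

\begin{lemma}[Copy lemma \cite{ZY98}]
\label{copy}
Let $\h$ be almost entropic on $E$ and let $A,R\subseteq E$. There is an almost
entropic extension of $\h$ by an element $a'$ such that $\h(a'|E)=\h(a'|R)$ and
$\h(a'R')=\h(AR')$ for all $R'\subseteq R$.
\end{lemma}

For an entropy function, one samples $X_{a'}$ afresh from the conditional law
of $X_A$ given $X_R$. The general case follows by taking limits.

\begin{lemma}[Ahlswede--K\"orner lemma \cite{MMRV02}, in the form of
{\cite[Section 3.2]{BBFP}}]
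\label{ak}
Let $\h$ be almost entropic on $E$ and let $A,R,W\subseteq E$. There is an
almost entropic extension of $\h$ by an element $u$ such that $\h(u|AR)=0$ and
$\h(X|u)=\h(X|W)$ for each $X\in\{A,R,AR\}$.
\end{lemma}

\section{Constructions}
\label{sec:con}

\subsection{Attaching wheels to an orthogonal array}
\label{sec:wheel}

Let $V$ be a set of $v$ symbols. Consider an $\oa(2,|J|+1,v)$ with rows indexed
by $\omega=(t,z)\in V^2$. Its columns are $y_\infty(\omega)=t$ and
$y_i(\omega)$, $i\in J$.

\begin{definition}
A \emph{quadruple} is a cyclic sequence $q=(i_0,i_1,i_2,i_3)$ in $J$, with
$i_k\ne i_{k+1}$ for all $k\in\mathbb Z_4$, together with an abelian group law
on $V$ in which
\begin{enumerate}
\item[(Q1)] $y_{i_0}+y_{i_2}=y_{i_1}+y_{i_3}$;
\item[(Q2)] each difference $y_{i_k}-y_{i_{k+1}}$ depends only on $t$.
\end{enumerate}
Different quadruples may use different group laws.
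\end{definition}

The pair $(y_{i_k},y_{i_{k+1}})$ takes each value in $V^2$ once. Hence the
difference in (Q2) is a bijective function of $t$.

\begin{construction}[Wheels]
Take a list of $w\ge1$ quadruples, with repetitions allowed. For each member
$q=(i_0,\dots,i_3)$ of the list take a wheel graph with spokes $b_{q,k}$ and
rim edges $a_{q,k}$, $k\in\mathbb Z_4$, where $a_{q,k}$ joins the outer ends of
$b_{q,k}$ and $b_{q,k+1}$. Call $i_k$ the \emph{label} of $a_{q,k}$. Let $N$
consist of $\infty$ and all edges of these wheels. The array $\mathbf T$ has
one row for each $\omega\in V^2$ and each $(s_{q,k})\in V^{4w}$, with entries
\[
  X_\infty=t,\qquad X_{b_{q,k}}=s_{q,k},\qquad
  X_{a_{q,k}}=y_{i_k}(\omega)-s_{q,k}-s_{q,k+1}.
\]
The last expression is evaluated in the group of $q$.
\end{construction}

A cycle through the hub of wheel $q$ uses one, two or three consecutive rim
edges. If it uses only $a_{q,k}$, or all rim edges but $a_{q,k}$, its
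\emph{shadow} is $i_k$. If it uses two rim edges, its shadow is $\infty$. The
rim itself has no shadow. For $A\subseteq N$, let $\sh(A)\subseteq
J\cup\{\infty\}$ consist of the shadows of the cycles contained in $A$,
together with $\infty$ if $\infty\in A$. Let $f(A)$ be the size of a largest
forest in $A-\infty$.

\begin{proposition}
\label{pvoa}
The function $\br(A)=f(A)+\min\{2,|\sh(A)|\}$ is the rank function of a matroid
$M$ of rank $4w+2$, and $\mathbf T$ is a $\voa(M,v)$.
\end{proposition}
\begin{proof}
Fix a wheel and drop the subscript $q$. Put $p_k=(-1)^ks_k$. Then
\[
  (-1)^kX_{b_k}=p_k,\qquad (-1)^kX_{a_k}=p_{k+1}-p_k+(-1)^ky_{i_k}.
\]
Up to sign, each entry is thus a potential difference plus a function of
$\omega$, the hub having potential $0$. The potentials cancel in the signed sum
of the entries around a cycle. By (Q1), that sum is $0$ for the rim and is
$\pm y_i$ for a cycle with shadow $i\in J$. By (Q2), it is a bijective function
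of $t$ for a cycle with shadow $\infty$.

Choose a row uniformly, and let $F$ be a largest forest in $A-\infty$. Given
$\omega$, the vector $X_F$ is uniform on $V^F$. Given $X_F$, the other entries
on $A-\infty$ and the sums around the cycles in $A$ determine each other. So
$X_A$ and $\bigl(X_F,(y_i)_{i\in\sh(A)}\bigr)$ determine each other. The latter
vector is uniform on $v^{\br(A)}$ values. Hence $\log v\cdot\br$ is an entropy
function. Thus $\br$ is an integer polymatroid with value $1$ on singletons,
which is to say a matroid, and $\mathbf T$ is a $\voa(M,v)$.
\end{proof}

The rank formula is a two-dimensional analogue of that for the lift matroid of
a gain graph \cite{Z91}. Let $Z$ be the set of all rim edges and $B$ the set of
all spokes. Let $Z_q$ and $B_q$ be their parts in wheel $q$. The next
proposition lists everything that we use about the dual.

\begin{proposition}
\label{pdual}
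The matroid $M^*$ is connected and has the following properties.
\begin{enumerate}
\item[(D1)] $Z$ is a circuit. For $Y\subseteq Z$, we have
$\infty\in\cl_{M^*}(Z-Y)$ if and only if all elements of $Y$ have the same
label.
\item[(D2)] For $Y=\{a_{q,k-1},a_{q,k}\}$, the spoke $b_{q,k}$ is not a loop
and lies in $\cl_{M^*}(Y)\cap\cl_{M^*}(Z-Y)$.
\item[(D3)] $\infty\in\cl_{M^*}\bigl(B_q\cup(Z-Z_q)\bigr)$ for each $q$.
\end{enumerate}
\end{proposition}
\begin{proof}
Once the spoke entries are fixed, a rim entry with label $i$ is equivalent to
$y_i$. So $M/B$ has rank $2$, and its parallel classes are $\{\infty\}$ and the
sets of rim edges with a given label. In particular $B\cup\infty$ is a
hyperplane of $M$. Now (D1) follows from \eqref{dualcl}.

For (D2) write $b=b_{q,k}$. Since $\br(N-b)=4w+2$, the element $b$ is not a
loop of $M^*$. The variable $s_{q,k}$ enters only the columns $Y\cup b$, so
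$b\notin\cl_M(N-Y-b)$. The set $(B-b)\cup Y\cup\infty$ contains one cycle, with
shadow $\infty$, and has rank $4w+1$. Adding $b$ raises the rank to $4w+2$. By
\eqref{dualcl}, these two facts give (D2).

The set $Z_q\cup(B-B_q)$ has empty shadow, so it does not span $\infty$ in $M$.
This gives (D3). Finally, every element outside the circuit $Z$ is a non-loop
spanned by $Z$, so $M^*$ is connected.
\end{proof}

\subsection{An orthogonal array with five group laws}
\label{sec:array}

Let $K=\GF(2^d)$ with $d\ge7$. Let $V=K^4$, with coordinates and unit vectors
$\be_g$ indexed by $g\in\mathbb Z_4$. Besides ordinary addition we use the four
operations
\[
  x\boxplus_g x'=x+x'+x_gx'_g\,\be_{g+1},\qquad g\in\mathbb Z_4.
\]
Each is an abelian group law, since $\boxplus_g$ acts as ordinary addition on
the coordinate $g$ and its extra term is symmetric and bilinear in that
coordinate.

Choose $1,\alpha,\beta,\beta',\xi,\xi',\theta\in K$ linearly independent over
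$\GF(2)$, and set
\[
 (\alpha_j)=(0,1,\alpha,1+\alpha),\qquad
 (\beta_l)=(0,\beta,\beta',\beta+\beta'),\qquad
 (\xi_g)=(0,\xi,\xi',\xi+\xi'),
\]
where $j,l,g$ run over $0,1,2,3$. Let $c_{00}=1$, let $c_{3l}=\alpha$ for all
$l$, and let all other $c_{jl}$ be $0$. For $t\in V$ put
\[
  \varepsilon_g=t_g^2\,\be_{g+1},\qquad
  \phi_{gjl}=\alpha_jt+c_{jl}\,\varepsilon_g .
\]
The set $J$ consists of the $64$ triples $gjl$ and three further indices
$*,m,m'$. The columns are
\begin{align}
  y_{gjl}&=\bigl(z+(\xi_g+\beta_l)t\bigr)\boxplus_g\phi_{gjl}\notag\\
         &=z+(\xi_g+\alpha_j+\beta_l)t+\alpha_jt_gz_g\,\be_{g+1}
           +\bigl(\alpha_j(\xi_g+\beta_l)+c_{jl}\bigr)\varepsilon_g,
           \label{ygjl}\\
  y_*&=z+\theta t,\notag\\
  y_m&=z+(\theta+\xi)t+\varepsilon_0+\varepsilon_1,\notag\\
  y_{m'}&=z+(\theta+\xi)t+\varepsilon_2+\varepsilon_3.\notag
\end{align}

\begin{lemma}
\label{loa}
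The columns $t$ and $y_i$, $i\in J$, form an $\oa(2,68,2^{4d})$.
\end{lemma}
\begin{proof}
Each column has the form $y_i=z+\mu_it+(\text{corrections})$ with $\mu_i\in K$.
A correction \emph{of type $g$} is a multiple of $\be_{g+1}$ that depends only
on $(t_g,z_g)$. The column $y_{gjl}$ uses at most the type $g$, and $y_*$ uses
none. The column $y_m$ uses types $0,1$, and $y_{m'}$ uses types $2,3$.

Given $t$ and one $y_i$, we recover $z$ one coordinate at a time. We start at a
coordinate that receives no correction and proceed cyclically.

Now take two indices with $\{i,i'\}\ne\{m,m'\}$. Then $\mu_i\ne\mu_{i'}$, and
some type $g$ is used by neither column. Go through the coordinates
$n=g+1,g+2,g+3,g$ in this order. At each step the corrections in coordinate $n$
are already known. So $y_i$ and $y_{i'}$ give $z_n+\mu_it_n$ and
$z_n+\mu_{i'}t_n$, hence $(t_n,z_n)$.

Finally, $y_m+y_{m'}=(t_3^2,t_0^2,t_1^2,t_2^2)$ determines $t$, and then $y_m$
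determines $z$. So any two columns determine $(t,z)$.
\end{proof}

\begin{lemma}
\label{lquad}
The following $34$ sequences are quadruples for the indicated group laws.
\begin{center}
\begin{tabular}{cllc}
\hline
kind & sequence & range & law\\
\hline
1 & $(g00,\ g10,\ g20,\ g30)$ & all $g$ & $\boxplus_g$\\
  & $(g0l,\ g1l,\ g3l,\ g2l)$ & all $g$, $l\ne0$ & $\boxplus_g$\\
2 & $(gj0,\ gj1,\ gj2,\ gj3)$ & all $g$, $j\ne0$ & $+$\\
3 & $(00l,\ 10l,\ 20l,\ 30l)$ & $l\ne0$ & $+$\\
4 & $(000,\ 100,\ *,\ m)$ and $(200,\ 300,\ *,\ m')$ & & $+$\\
5 & $(m,\ m',\ m,\ m')$ & & $+$\\
\hline
\end{tabular}
\end{center}
\end{lemma}
\begin{proof}
In kind 1, the four columns are obtained from one function of $(t,z)$ by
$\boxplus_g$-adding functions of $t$. This gives (Q2). For (Q1) we compute
\begin{align*}
 \phi_{g00}\boxplus_g\phi_{g20}&=\alpha t+\varepsilon_g
   =\phi_{g10}\boxplus_g\phi_{g30},\\
 \phi_{g0l}\boxplus_g\phi_{g3l}&=(1+\alpha)t+\alpha\varepsilon_g
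   =\phi_{g1l}\boxplus_g\phi_{g2l}\qquad(l\ne0).
\end{align*}
In the other kinds, (Q1) says that the four columns sum to $0$. For $j\ne0$,
\eqref{ygjl} gives $y_{gjl}=y_{gj0}+\beta_l(t+\alpha_j\varepsilon_g)$, and
$\sum_l\beta_l=0$. This settles kind 2. Kind 3 follows from
$y_{g0l}=z+(\xi_g+\beta_l)t$ for $l\ne0$. Kind 4 follows from
$y_{g00}=z+\xi_gt+\varepsilon_g$ and $\xi_0+\xi_1=\xi_2+\xi_3=\xi$. Kind 5 is
immediate.
\end{proof}

Let $G$ be the graph on $J$ in which cyclically consecutive entries of these
quadruples are adjacent.

\begin{lemma}
\label{lgraph}
In the $33$ quadruples of kinds 1--4, the indices $m$ and $m'$ occur once each
and every other index occurs twice. The graph $G$ is connected, and stays
connected when any one vertex is deleted.
\end{lemma}
\begin{proof}
The first claim is read off from the table. Form a graph $G'$ whose nodes are
the $33$ quadruples, with one edge for each index that occurs twice. For each
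$g$, the nodes of kinds 1 and 2 form a $K_{4,3}$. Each of the three nodes of
kind 3 is joined to all four of these subgraphs. The two nodes of kind 4 are
joined to each other, and each is joined to two of the subgraphs. So $G'$ is
connected and has no bridge. Deleting an index removes at most one edge of
$G'$, and it leaves the other entries of each of the $33$ quadruples connected
in $G$.
\end{proof}

Apply the wheel construction to \emph{three copies} of the list in Lemma
\ref{lquad}, so that $w=102$. Call the resulting matroid $M_0$. It has $817$
elements and rank $410$, and it does not depend on $d$. Proposition \ref{pvoa}
gives the following.

\begin{proposition}
\label{pent}
$2^{4d}\in\chi_{M_0}$ for every $d\ge7$.
\end{proposition}

\section{P-characteristic sets}
\label{sec:pst}

\subsection{The dual of $M_0$}

Let $Z$ be a circuit of a polymatroid $\h$, and let
$\emptyset\ne A\subsetneq Z$. A \emph{splitting point} for $A$ is a point in
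$\cl(A)\cap\cl(Z-A)$. For example, each $e\in Z$ is a splitting point for
$\{e\}$, and by (D2) each spoke is one for the two rim edges that it meets.

We first give a criterion for adjoining a splitting point. It is in the spirit
of the Ingleton--Main lemma \cite{IM75} and its entropic version
\cite{MMRV02}. Put $R=Z-A$. A pair $Y\subseteq R$ is \emph{linked over $A$} if
some element $c$ satisfies
\[
  c\in\cl(R)\cap\cl(Z-Y),\qquad \h(c|R-Y)=1.
\]
If $Y$ has a splitting point $c$, then $Y$ is linked over every $A$ disjoint
from it, because $I(c;R-Y)\le I(Y;R-Y)=0$.

\begin{lemma}
\label{lsplit}
Let $\h$ be almost entropic, and suppose that the pairs linked over $A$ form a
connected graph on $R$. Then some almost entropic extension of $\h$ has a
splitting point for $A$.
\end{lemma}
\begin{proof}
If $|R|=1$, the element of $R$ is a splitting point. Let $|R|\ge2$. By Lemma
\ref{copy}, adjoin a copy $a'$ of $A$ over $\cl(R)$. Then $\h(a')=|A|$ and
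\[
  \h(a'|Z)=\h(a'|R)=\h(A|R)=|A|-1.
\]
For $Y\subseteq R$ put $\delta(Y)=\h(a'|Z-Y)$, so that $\delta(Y)\ge|A|-1$.
Call $Y$ \emph{tight} if equality holds.

A linked pair $Y$, with element $c$, is tight. Indeed,
\[
 \delta(Y)=\h\bigl(a'\,\big|\,(Z-Y)c\bigr)
 \le\h\bigl(a'\,\big|\,(R-Y)c\bigr)
 =\h\bigl(A\,\big|\,(R-Y)c\bigr)=(|Z|-2)-(|R|-1)=|A|-1 .
\]
If $Y\cap Y'\ne\emptyset$, then $\h$ agrees with cardinality on the subsets of
$Z-(Y\cap Y')$. Submodularity therefore gives
\[
  \delta(Y\cup Y')+\delta(Y\cap Y')\le\delta(Y)+\delta(Y').
\]
So the union of two intersecting tight sets is tight. By connectivity $R$ is
tight, that is, $\h(a'|A)=|A|-1$.

We now have $I(a';X)=1$ for each $X\in\{A,R,Z\}$. Lemma \ref{ak} with
$W=\{a'\}$ gives an element $u$ with $\h(u|Z)=0$ and $I(u;X)=1$ for the same
three sets. Thus $\h(u)=1$ and $\h(u|A)=\h(u|R)=0$.
\end{proof}

\begin{lemma}
\label{lall}
If $\br_{M_0^*}$ is almost entropic, then it has an extension in which every
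nonempty proper subset of the circuit $Z$ has a splitting point.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lsplit} repeatedly, in three rounds. Throughout, a pair of
adjacent rim edges has a splitting point by (D2).

First let $A$ be a pair with a common label $i$. By (D1), any pair with a
common label other than $i$ is linked over $A$, with $c=\infty$. Since $G-i$ is
connected, these pairs and the adjacent pairs connect all rim edges whose label
is not $i$. Each remaining rim edge outside $A$ is adjacent to one of those. So
we may adjoin splitting points for all pairs with a common label.

Next let $A$ be any pair. One of the three copies of the list has no rim edge
in $A$. Since $G$ is connected, the rim edges of that copy are connected by
adjacent pairs and pairs with a common label. Every other rim edge shares its
label with one of them. So we may adjoin splitting points for all pairs.

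Now for any $A$, every pair in $Z-A$ is linked over $A$. This completes the
proof.
\end{proof}

The next lemma identifies the configuration formed by these points. Let
$\mathbb P$ be the $\GF(2)$-space of subsets of $Z$ under symmetric difference,
with each set identified with its complement. Then $\dim\mathbb P=|Z|-1$.

\begin{lemma}
\label{lbin}
Let $Z$ be a circuit of a polymatroid $\h$, with $|Z|\ge5$. Suppose that each
nonempty proper subset $A$ has a splitting point $u_A=u_{Z-A}$, where
$u_{\{e\}}=e$.
\begin{enumerate}
\item[(a)] For a partition of $Z$ into nonempty sets $X,Y,U$, any two of
$u_X,u_Y,u_U$ span the third.
\item[(b)] Suppose that $\h(u_{\{e,e'\}},u_{\{e,e''\}},u_{\{e',e''\}})\le2$ for
some distinct $e,e',e''\in Z$. For a subspace $L\subseteq\mathbb P$, put
$u(L)=\{u_A:0\ne A\in L\}$. Then $\h(u(L))=\dim L$, and the points belonging to
any spanning set of $L$ span $u(L)$.
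\end{enumerate}
\end{lemma}
\begin{proof}
Proper subsets of $Z$ are independent. So the points $u_{X_1},\dots,u_{X_n}$
are independent whenever the $X_i$ are disjoint and do not cover $Z$.

(a) The set $T=\{u_X,u_Y,u_U\}$ lies in each of $\cl(XY)$, $\cl(XU)$ and
$\cl(YU)$. By \eqref{meet}, $\h(T|X)\le I(Y;U|X)=1$. Also
$I(T;X)\le I(YU;X)=1$. Thus $\h(T)\le2$, while any two of its points are
independent.

(b) Call a partition $\{X,Y,U,W\}$ of $Z$ into four nonempty sets
\emph{binary} if $\h(u_{XY},u_{XU},u_{XW})\le2$. Since $u_{XW}=u_{YU}$, and so
on, this condition is symmetric in the four parts. Any two of these three
points are independent: for example, by (a), the points $u_{XY},u_{XU},u_X$
span $u_X,u_Y,u_U$. So in a binary partition any two of them span the third.

Let $X,Y,U,W,O$ be a partition into five nonempty sets, and suppose that
$\{X,Y,U,WO\}$ is binary. Put
\[
  P=\{u_X,u_Y,u_W\},\qquad Q=\{u_{XU},u_{YU},u_{XYUW}\}.
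\]
By (a), $P$ spans $u_{XY},u_{XW},u_{YW}$. The set $Q$ spans $u_{XW}$ and
$u_{YW}$ by (a), and it spans $u_{XY}$ by assumption. Together $P$ and $Q$ span
$u_X,u_Y,u_U,u_W$, so $I(P;Q)\le3+3-4=2$. By \eqref{meet}, the partition
$\{X,Y,UO,W\}$ is binary.

Thus a binary partition stays binary when we move part of one block to another,
leaving the first block nonempty. These moves are reversible. They take any
partition into four blocks to one with three singleton blocks, and they allow
any of those singletons to be replaced by any element of the fourth block. One
such partition is binary by hypothesis, so all partitions into four blocks are
binary.

It follows that $u_{A\triangle A'}\in\cl(u_A,u_{A'})$ for distinct nonzero
$A,A'\in\mathbb P$. Indeed, $A$ and $A'$ cut $Z$ into three or four nonempty
parts, and we use (a) or the binary property accordingly. So a spanning set of
$L$ gives points that span $u(L)$. Since
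$\h(u(\mathbb P))=|Z|-1=\dim\mathbb P$, every basis of $\mathbb P$ gives
independent points. Extending a basis of $L$ to one of $\mathbb P$ gives
$\h(u(L))=\dim L$.
\end{proof}

\begin{proposition}
\label{pnot}
The rank function of $M_0^*$ is not almost entropic.
\end{proposition}
\begin{proof}
Suppose that it is, and let $\h$ be the extension given by Lemma \ref{lall}.
Choose the splitting points $u_A$ as in Lemma \ref{lbin}, taking the spokes for
the pairs of adjacent rim edges.

We first verify the hypothesis of Lemma \ref{lbin}(b). Take a wheel of kind 5.
Its rim edges $a_0,a_1,a_2,a_3$ have labels $m,m',m,m'$. Let $O$ be the rest of
$Z$, and write $u_{kn}$ for $u_{\{a_k,a_n\}}$. The point $u_{02}$ lies in
$\cl(Oa_0a_2)\cap\cl(Oa_1a_3)$, and by (D1) so does $\infty$. By \eqref{meet},
\[
  \h(\infty,u_{02}|O)\le2+2-3=1 .
\]
But $\h(\infty|O)=1$ by (D1), so $u_{02}\in\cl(O,\infty)$. By (D3),
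$\infty\in\cl(O,u_{01},u_{12},u_{23},u_{30})$. By Lemma \ref{lbin}(a),
$u_{23}\in\cl(O,u_{01})$ and $u_{30}\in\cl(O,u_{12})$. Therefore
$\h(u_{01},u_{12},u_{02}|O)\le2$. These three points lie in $\cl(a_0a_1a_2)$,
which is independent of $O$. So $\h(u_{01},u_{12},u_{02})\le2$, as required.

For $\rho\subseteq Z$ of even size, let
$L_\rho=\{A\in\mathbb P:|A\cap\rho|\text{ is even}\}$. Let $\mc R$ be the
family of those $\rho$ with $\infty\in\cl(u(L_\rho))$. It has three properties.

\emph{(i) $\mc R$ is closed under symmetric difference.} Let
$\rho,\rho'\in\mc R$, and put $L=L_\rho$ and $L'=L_{\rho'}$. By \eqref{meet}
and Lemma \ref{lbin}(b),
\[
  \h\bigl(\infty,u(L\cap L')\bigr)\le\dim L+\dim L'-\dim(L+L')
  =\h\bigl(u(L\cap L')\bigr).
\]
So $u(L\cap L')$ spans $\infty$, and $L\cap L'\subseteq L_{\rho\triangle\rho'}$.

\emph{(ii) A pair $\rho$ is in $\mc R$ if and only if its elements have the
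same label.} The singletons of $Z-\rho$ form a basis of $L_\rho$, so
$\cl(u(L_\rho))=\cl(Z-\rho)$. Now apply (D1).

\emph{(iii) Every rim $Z_q$ is in $\mc R$.} This follows from (D3), since
$u(L_{Z_q})$ contains $B_q$ and $Z-Z_q$.

Take one copy of each of the $33$ quadruples of kinds 1--4. By (i) and (iii),
the union of their rims is in $\mc R$. By Lemma \ref{lgraph}, this union
consists of one edge labelled $m$, one edge labelled $m'$, and $65$ pairs with
a common label. Removing those pairs by (i) and (ii), we find in $\mc R$ a pair
with labels $m$ and $m'$. This contradicts (ii).
\end{proof}

Propositions \ref{pdual}, \ref{pent} and \ref{pnot} prove our main theorem.

\begin{theorem}
\label{main}
There is a connected matroid $M_0$ on $817$ elements such that
$2^{4d}\in\chi_{M_0}$ for all $d\ge7$, while the rank function of $M_0^*$ is
not almost entropic. In particular $\chi_{M_0^*}=\emptyset$, so \eqref{conj} is
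false and the class of entropic matroids is not closed under duality.
\end{theorem}

\subsection{The class of $U_{2,4}$}

This subsection is independent of the construction above. We use three matroids
of rank $3$ on seven elements \cite[Appendix]{O11}. The matroid $O_7$ is
$M(K_4)$ with a point added freely to one triangle. A \emph{spike} here is a
simple matroid of rank $3$ that is the union of three lines $\{t,a_i,b_i\}$,
$i=1,2,3$. The non-Fano matroid $F_7^-$ is a spike. So is $P_7$, whose only
further three-point lines are $\{a_1,a_2,a_3\}$ and $\{b_1,b_2,b_3\}$.

\begin{lemma}
\label{lspike}
If $S$ is a spike, then $\chi_{S^*}\subseteq\chi_S$.
\end{lemma}
\begin{proof}
Take a $\voa(S^*,v)$, and let $\pi_i\in V^2$ be the sub-row on $\{a_i,b_i\}$.
In $S^*$, the union of any two of these pairs is a circuit of rank $3$, and all
three pairs have rank $4$. Form the tripartite graph that joins values of
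$\pi_i$ and $\pi_j$ when they occur in a common row. Each vertex has $v$
neighbours in each other part. By the ranks, its two neighbourhoods are
completely joined to each other. Hence the graph is a disjoint union of $v$
copies of $K_{v,v,v}$.

Add a column $u$ that names the component. Then $u$ is a function of each
$\pi_i$, and any two of $u,a_i,b_i$ determine the third. Now keep the rows with
a fixed entry in column $t$, and discard that column. The old columns form a
$\voa((S\setminus t)^*,v)$, and $\{u,a_i\}$ and $\{u,b_i\}$ are both equivalent
to $\{a_i,b_i\}$. So we have a VOA of a spike with $u$ in place of $t$. Its
three-point lines avoiding $u$ are the complements of those of $S\setminus t$.
Exchanging $a_i$ with $b_i$ for all $i$ shows that this spike is isomorphic to
$S$.
\end{proof}

\begin{lemma}
\label{lpar}
If $v\equiv2\pmod4$, then $v$ is not in the p-characteristic set of $F_7^-$,
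$P_7$, $O_7$ or any of their duals.
\end{lemma}
\begin{proof}
We use the following observation.
\begin{quote}
$(*)$ There are no three vectors $\kappa_1,\kappa_2,\kappa_3\in\{\pm1\}^v$,
each with sum $0$, whose entrywise product is $1$.
\end{quote}
Indeed, the entries of $(1+\kappa_1)(1+\kappa_2)$ would be multiples of $4$
with sum $v$.

Mat\'u\v{s} \cite{M99} proved that $\chi_{F_7^-}$ contains only odd integers.
He also proved that in a $\voa(M(K_4),v)$, the Latin square on a triangle can
be relabelled as $g_1g_2g_3=1$ in a group of order $v$. By Lemma \ref{lspike},
it remains to treat $O_7$, $O_7^*$ and $P_7$.

Each of $O_7$ and $O_7^*$ has a triangle that is also a triangle of an
$M(K_4)$-minor and is contained in a cocircuit. In $O_7$, take the triangle to
which the point was added. In $O_7^*$, take the complement of the four-point
line of $O_7$. In either case, the entries on this triangle satisfy
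$g_1g_2g_3=1$ in a group of order $v$. Fixing the entries outside the cocircuit
leaves $v$ rows, in which each $g_i$ takes every value once. The sign of the
regular representation maps the group onto $\{\pm1\}$, because an involution
acts as $v/2$ transpositions. The signs of $g_1,g_2,g_3$ contradict $(*)$. This
is the classical argument that such a group has no complete mapping.

Now take a $\voa(P_7,v)$. Each symbol $c$ in column $t$ gives bijections
$\pi_{c,i}$ from the symbols of $a_i$ to those of $b_i$. They carry the Latin
square $\Lambda$ on $a_1,a_2,a_3$ to the one on $b_1,b_2,b_3$. Relabel so that
these bijections are identities for one value of $c$. Then every
$(\pi_{c,1},\pi_{c,2},\pi_{c,3})$ preserves $\Lambda$. Also,
$c\mapsto\pi_{c,i}(x)$ is a bijection for each $i$ and $x$.

Let $\eta_i(x)$ be the sign of the permutation that $\Lambda$ induces between
the other two coordinates when the $i$th is $x$. The parity relation for Latin
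squares (see \cite{FHW}) states that
\begin{equation}
  \label{parity}
  \prod_{i=1}^3\prod_x\eta_i(x)=(-1)^{v(v-1)/2}=-1 .
\end{equation}
Put $\kappa_i(c)=\prod_{j\ne i}\operatorname{sgn}\pi_{c,j}$. Then
$\kappa_1\kappa_2\kappa_3=1$ and
$\eta_i(\pi_{c,i}(x))=\kappa_i(c)\eta_i(x)$. If $\kappa_i$ is identically $1$,
then $\eta_i$ is constant and $\prod_x\eta_i(x)=1$. Otherwise some $\pi_{c,i}$
reverses $\eta_i$. In that case $\eta_i$ has sum $0$, hence so has $\kappa_i$,
and $\prod_x\eta_i(x)=-1$. By \eqref{parity}, the second case occurs for an odd
number of $i$. It cannot occur just once, since $\kappa_1\kappa_2\kappa_3=1$.
So it occurs three times, contrary to $(*)$.
\end{proof}

Let
\[
 \mc F=\{U_{2,5},\,U_{3,5},\,F_7,\,F_7^*,\,F_7^-,\,(F_7^-)^*,\,
          P_7,\,P_7^*,\,O_7,\,O_7^*\},
\]
and let $\mc W^r$ be the whirl of rank $r$, so that $\mc W^2=U_{2,4}$.

\begin{lemma}
\label{lstruct}
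A $3$-connected matroid $M$ with no minor in $\mc F$ is regular or is a whirl.
\end{lemma}
\begin{proof}
The first four members of $\mc F$ are the excluded minors for ternary matroids,
so $M$ is ternary. If it is also binary, it is regular. Assume that $M$ is
neither binary nor a whirl. Then it has a $\mc W^2$-minor and is not a wheel.

We use Coullard's form of the Splitter Theorem \cite[Section 12.3]{O11}. Let
$M$ be $3$-connected and neither a wheel nor a whirl. Let $M'$ be a minor of
$M$, where either $M'=\mc W^3$, or $M'=\mc W^2$ and $M$ has no $\mc W^3$-minor.
Then $M$ has a $3$-connected minor that is a single-element extension or
coextension of $M'$.

For $M'=\mc W^2$ that minor would be $U_{2,5}$ or $U_{3,5}$. So, after
dualizing if necessary, $M$ has as a minor a simple ternary single-element
extension of $\mc W^3$. Ternary representations are unique, and $\mc W^3$ is
represented by the vectors $\be_i$ and $\be_i+\be_j$ in $\GF(3)^3$. Seven
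projective points remain. Each of the three points $\be_i-\be_j$ gives $O_7$.
The point $(1,1,1)$ gives $F_7^-$. Each of the three permutations of
$(1,1,-1)$ gives $P_7$. Every case is a contradiction.
\end{proof}

Since $3\in\chi_M$ only for ternary $M$ \cite{BC94}, Lemmas \ref{known},
\ref{lpar} and \ref{lstruct} give the following.

\begin{proposition}
\label{pconv}
If $\chi_M$ contains $3$ and some $v\equiv2\pmod4$, then $M$ has no minor in
$\mc F$, and each of its $3$-connected components is regular or a whirl.
\end{proposition}

It remains to ask which whirls can occur.

\begin{proposition}
\label{pwhirl}
Let $v=2n$, where $n$ is a power of an odd prime $p$. If $r>v^2-3v+3$, then
$v\notin\chi_{\mc W^r}$. In particular, $10\notin\chi_{\mc W^r}$ for $r\ge74$.
\end{proposition}
\begin{proof}
Take a $\voa(\mc W^r,v)$. The triangle formed by the $k$th rim element and its
two spokes gives a sharply transitive set $\Sigma_k$ of $v$ permutations, one
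for each rim symbol. Both the spokes and the rim are bases. Hence every product
in $\Sigma_r\cdots\Sigma_1$ has exactly one fixed point.

Let $L_k$ be the rational span of the permutation matrices in
$\Sigma_k\cdots\Sigma_1$. Then $\dim L_1=v$ and
$\dim L_k\le\dim L_{k+1}\le(v-1)^2+1$. By the bound on $r$, we have
$\dim L_k=\dim L_{k+1}$ for some $k<r$. Then $\sigma L_k=L_{k+1}$ for every
$\sigma\in\Sigma_{k+1}$. So $L_k$ is invariant under left multiplication by the
transitive group $H$ generated by $\Sigma_{k+1}^{-1}\Sigma_{k+1}$.

Fix $\pi\in\Sigma_k\cdots\Sigma_1$ and $\pi'\in\Sigma_r\cdots\Sigma_{k+1}$. For
$X\in L_k$, the trace of $\pi'X$ equals the common row sum of $X$, since this
holds on a spanning set. Take $X=h\pi$ and put $g=\pi\pi'$. We find that $hg$
has exactly one fixed point for every $h\in H$.

Every orbit of a Sylow $p$-subgroup $H_p$ of $H$ has length a power of $p$
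divisible by $n$. So $H_p$ has exactly two orbits, both of length $n$. The
permutation $g$ keeps the same number $j$ of points inside each orbit. The
average number of fixed points of $hg$ over $h\in H_p$ is then $2j/n$. This
cannot equal $1$, because $n$ is odd.
\end{proof}

\begin{remark}
Proposition \ref{pwhirl} contradicts \cite[Proposition 9]{CCB}, which asserts
that $\chi_{\mc W^r}=\chi_{U_{2,4}}$ for all $r$, and hence also
\cite[Theorem 7]{CCB} as stated. The difficulty is in the inductive step there.
If the array built from a $\voa(\mc W^2,v)$ were a $\voa(\mc W^3,v)$, then
together with the old rim column that it replaces it would be a $\voa(O_7,v)$.
By Lemma \ref{lpar}, this is impossible for $v\equiv2\pmod4$.
\end{remark}

Since $\mc W^r$ is a minor of $\mc W^{r+1}$, the sets $\chi_{\mc W^r}$ decrease
with $r$. Let $r_0$ be the largest $r$ with $\chi_{\mc W^r}=\chi_{U_{2,4}}$. By
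Proposition \ref{pwhirl}, $2\le r_0\le73$.

\begin{theorem}
\label{class}
The following conditions on a matroid $M$ are equivalent.
\begin{enumerate}
\item $\chi_M\supseteq\chi_{U_{2,4}}$.
\item $M$ has no minor in $\mc F\cup\{\mc W^{r_0+1}\}$.
\item Each $3$-connected component of $M$ is regular or is a whirl of rank at
most $r_0$.
\end{enumerate}
Moreover, $\chi_M=\chi_{U_{2,4}}$ if and only if these conditions hold and $M$
is not regular.
\end{theorem}
\begin{proof}
Since $3,10\in\chi_{U_{2,4}}$, condition 1) implies 2) by Proposition
\ref{pconv}, Lemma \ref{known} and the definition of $r_0$. Condition 2)
implies 3) by Lemma \ref{lstruct}. Under 3), Lemma \ref{known} shows that
$\chi_M=\chi_{U_{2,4}}$ if some component is a whirl, and that
$\chi_M=\{v:v\ge2\}$ otherwise. The second case occurs exactly when $M$ is
regular.
\end{proof}

In particular, the set of excluded minors asked for in \cite[Question 3]{CCB}
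is finite. It consists of the minor-minimal members of
$\mc F\cup\{\mc W^{r_0+1}\}$. The four matroids identified there do not
complete the list, since $P_7$ is ternary and lies outside the class.

\section{Discussion}
\label{sec:disc}

\subsection{Representations}

A matroid is \emph{multilinear}, or \emph{folded linear}, if some positive
multiple of its rank function is the dimension function of an arrangement of
subspaces over a field. Multilinear matroids are entropic, and they are closed
under duality \cite[Section 2.1]{BBFP}. Theorem \ref{main} therefore answers
the question of Simonis and Ashikhmin.

\begin{corollary}
The entropic matroid $M_0$ is not multilinear over any field.
\end{corollary}

\subsection{Applications to secret sharing}

For an access structure $\mc A$, let $\sigma(\mc A)$ be the infimum, over all
perfect schemes, of the ratio of the largest share entropy to the entropy of
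the secret. Let $\lambda(\mc A)$ be the same infimum over multilinear schemes.
The \emph{port} of a matroid at an element $e$ is the access structure whose
qualified sets are those that span $e$. Its dual $\mc A^*$ is the port of the
dual matroid at $e$.

\begin{corollary}
Every port $\mc A$ of $M_0$ has an ideal perfect scheme, with a $28$-bit secret
and $816$ participants. Nevertheless $\sigma(\mc A^*)>1$ and
$\lambda(\mc A)>1$.
\end{corollary}
\begin{proof}
A uniformly chosen row of the $\voa(M_0,2^{28})$ is an ideal scheme for
$\mc A$. Suppose that $\sigma(\mc A^*)=1$. Take schemes for $\mc A^*$ whose
ratios tend to $1$, and divide their entropy functions by the entropy of the
secret. Since $\mc A^*$ is connected, every share has entropy at least that of
the secret. So a subsequence converges to an almost entropic polymatroid that
realizes $\mc A^*$ and has value $1$ on all singletons. By the theorem of
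Brickell--Davenport and Blakley--Kabatianski \cite[Section 3]{C21}, a connected
access structure is realized by at most one polymatroid with value $1$ on all
singletons. The limit is thus $\br_{M_0^*}$, contrary to Theorem \ref{main}.
Finally, $\lambda(\mc A)=\lambda(\mc A^*)\ge\sigma(\mc A^*)$ by the duality of
linear schemes \cite[Section 2]{C21}.
\end{proof}

This disproves both Conjecture 1 and Conjecture 2 of \cite{C21}. Our argument
gives no explicit value for the gap.

\begin{question}
Is $\sigma(\mc A^*)$ bounded as $\mc A$ ranges over the ideal access
structures?
\end{question}

\subsection{Small matroids}

We have not tried to minimize $M_0$. Its construction says nothing about
uniform matroids, which motivated part of the discussion of duality in
\cite{CCB}.

\begin{question}
Is $\chi_{U_{t,n}}=\chi_{U_{n-t,n}}$ for all $t$ and $n$?
\end{question}

The integer $r_0$ in Theorem \ref{class} is also undetermined. A negative
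answer to the next question would give $r_0=2$. The excluded minors would then
be exactly $U_{2,5}$, $U_{3,5}$, $F_7$, $F_7^*$ and $\mc W^3$.

\begin{question}
Does a $\voa(\mc W^3,10)$ exist?
\end{question}

\end{document}
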